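\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathcal{C}}}
\newcommand{\I}{{\mathcal{I}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\Q}{{\mathcal{Q}}}
\newcommand{\X}{{\mathcal{X}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dg}{\operatorname{diag}}
\newcommand{\wlim}{\operatorname*{w^*\text{-}lim}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Bounded homomorphisms of group algebras}
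\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ and $H$ be discrete groups. We show that the bounded homomorphisms from $\ell^1(G)$ to $\ell^1(H)$ are precisely the direct summands of piecewise affine homomorphisms, which are built explicitly from subgroups of $G\times H$ and their finite dimensional unitary representations. This solves the homomorphism problem for discrete groups, going beyond the abelian case of Cohen and the contractive case of Greenleaf. It follows that if $\ell^1(G)$ and $\ell^1(H)$ are isomorphic, or merely Morita equivalent, then $G$ and $H$ are virtually isomorphic. If the FC-center of $H$ is central and torsion-free, for instance if $H$ is ICC or torsion-free nilpotent, then $G$ and $H$ are isomorphic. For these groups this removes the norm restrictions in the theorems of Wendel and of Kalton and Wood. A similar result is proven for connected Lie groups with trivial center.
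\end{abstract}

\maketitle

\section{Introduction}

Two classical problems on convolution algebras stand behind this paper. The first is the homomorphism problem, which asks for a description of the bounded homomorphisms $L^1(G)\to M(H)$, where $G$ and $H$ are locally compact groups. For abelian groups it was solved in 1960 by Cohen \cite{Coh}, after earlier work of Beurling and Helson \cite{BH} and others: the homomorphisms are given by piecewise affine maps between the dual groups. For non-abelian groups Greenleaf \cite{Gre} described the \emph{contractive} homomorphisms, and his work was developed further by Stokke \cite{Sto}. Cohen's method has a counterpart for Fourier algebras \cite{IS}, but it works with the Gelfand transform and so it does not apply to non-commutative group algebras. To the best of our knowledge, the problem without a norm restriction has remained open even when both groups are discrete.

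The second problem asks how much of $G$ is remembered by the algebra $L^1(G)$. Wendel \cite{Wen} proved that a contractive isomorphism $L^1(G)\to L^1(H)$ comes from a group isomorphism and a character. Kalton and Wood \cite{KW} proved that $G$ and $H$ are isomorphic as soon as there is an algebra isomorphism of norm less than $1.246$, or less than $\sqrt2$ if the groups are abelian or connected. The recent rigidity theorems for convolution algebras on $L^p$-spaces in \cite{CGT, GG, GT} concern isometric or contractive maps as well. Some hypothesis is needed, since the two groups of order four have isomorphic group algebras. The theorem of Beurling and Helson, by which torsion-free abelian groups require no bound at all, suggests that the hypothesis should be placed on the group rather than on the norm.

We settle the first problem for all discrete groups. Consider a subgroup $\Gamma$ of $G\times H$ which meets $H$ in a finite group and projects onto a finite index subgroup $G_0$ of $G$. A finite dimensional unitary representation $\rho$ of $\Gamma$ gives the matrix valued multiplicative map
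\begin{equation}\label{eq;affine}
m_0(g)=\frac{1}{|\Gamma\cap H|}\sum_{h\,:\,(g,h)\in\Gamma}\rho(g,h)\otimes h, \qquad g\in G_0,
\end{equation}
which can be induced to $G$. We call the finite direct sums of such induced maps piecewise affine. Theorem~\ref{thm;main}, our central result, shows that every bounded homomorphism $\ell^1(G)\to\ell^1(H)$ is a direct summand of a piecewise affine one. The case $G=\bbZ$ is a Beurling--Helson theorem for arbitrary discrete groups (Corollary~\ref{cor;BH}).

We then turn to the second problem. Theorem~\ref{thm;virtual} shows that two discrete groups with isomorphic, or just Morita equivalent, $\ell^1$-algebras are isomorphic up to finite index subgroups and finite kernels. In Theorem~\ref{thm;rigid} we assume that the FC-center of $H$ is central and torsion-free, and we show that $\ell^1(H)$ determines $H$ among all discrete groups. This covers every group with infinite conjugacy classes (ICC) and every torsion-free nilpotent group. For ICC groups each isomorphism is one of Wendel's, up to an inner automorphism (Proposition~\ref{prop;icc}). By passing to multiplier algebras we also reach non-discrete groups, among them the connected Lie groups with trivial center (Theorem~\ref{thm;lc}).

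The plan of the proof has a parallel in the work of Kakariadis, Katsoulis and Li \cite{KKL} on stable isomorphisms of operator algebras. There an isometric isomorphism matches the minimal projections of two $c_0$-diagonals, and it is analyzed one block at a time by means of rank-one compressions \cite[Theorem 2.5]{KKL}. Our maps are not isometric and no diagonal is given in advance, so we have to produce one. In Theorem~\ref{thm;diag} we attach to any bounded homomorphism a family of mutually orthogonal idempotents which is permuted by $G\times H$, and everything else is read off from its blocks. The way in which commutativity forces a block to have rank one in Theorem~\ref{thm;rigid} is that of \cite[Theorem 3.4]{KKL}.

The construction of the diagonal combines the concentration-compactness idea of Lions \cite{Lio} with the use of minimal idempotent ultrafilters to detect compact orbits, as in Bergelson \cite{Ber}. The fixed point argument in Theorem~\ref{thm;main} is in the style of Johnson and Ringrose \cite{JR}. We were also guided by a theorem of Ioana, Popa and Vaes \cite[Theorem 3.1]{IPV}, who recognize a group inside a group factor under the assumption that its largest Fourier coefficients are bounded below. We do not use that theorem, but it is the closest relative of Proposition~\ref{prop;icc} that we know.

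Until Theorem~\ref{thm;lc}, the groups $G$ and $H$ are discrete and of any cardinality. We identify group elements with point masses, and we view $G$ and $H$ as subgroups of $G\times H$. A rectangular matrix $a$ over $\ell^1(H)$ is regarded as a matrix valued function on $H$, with $\|a\|=\sum_h|a(h)|$, where $|\cdot|$ is the operator norm between Euclidean spaces. The weak* topology is the one coming from $c_0(H)$, so that multiplication is separately weak* continuous. The word compact refers to the norm topology unless we say otherwise. A \emph{representation} is a bounded multiplicative map $\pi\colon G\to M_n(\ell^1(H))$, which need not be unital. Representations are the restrictions to $G$ of the bounded homomorphisms $\ell^1(G)\to M_n(\ell^1(H))$.

\section{Homomorphisms and their diagonals}

Our first two lemmas are standard facts on ultrafilters, and we give the short proofs.

\begin{lemma}\label{l;omega}
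There is an ultrafilter $\omega$ on $G$ with the following properties:
\begin{itemize}
\item[\textup{(i)}] $\lim_{g\to\omega}\Phi(g)=\lim_{g\to\omega}\lim_{g'\to\omega}\Phi(gg')$, for every map $\Phi$ from $G$ to a compact Hausdorff space;
\item[\textup{(ii)}] for every $A\in\omega$ there is a finite set $F\subseteq G$ with $G=FAA^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
The semigroup $\beta G$ has a minimal left ideal $J$, which is a minimal closed $G$-invariant set and contains an idempotent $\omega$ \cite[Chapters 2 and 4]{HS}. Item (i) says that $\omega\omega=\omega$. If $A\in\omega$, then $\overline A\cap J$ is a non-empty open subset of $J$, and so $J\subseteq F\overline A$ for a finite set $F$. Given $g\in G$, choose $t\in F$ with $g\omega\in t\overline A$. Then $g^{-1}tA\in\omega$, so this set meets $A$ and $g\in tAA^{-1}$.
\end{proof}

We fix such an $\omega$. Limits over $g\in G$ and the words ``almost every'' will refer to it. Let $H^\omega$ be the set of maps $\theta\colon G\to H$, modulo equality almost everywhere. For a bounded family $(a_g)_{g\in G}$ of matrices of a fixed size over $\ell^1(H)$ we write
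\[
a^\omega(\theta)=\lim_g a_g(\theta(g)),\qquad\theta\in H^\omega.
\]

\begin{lemma}\label{l;discrete}
If $(a_g)$ and $(b_g)$ are bounded families of compatible sizes, then we have $\sum_\theta|a^\omega(\theta)|\leq\sup_g\|a_g\|$ and
\[
\lim_g\sum_{h\in H}b_g(h)a_g(h)=\sum_{\theta\in H^\omega}b^\omega(\theta)a^\omega(\theta).
\]
\end{lemma}

\begin{proof}
Finitely many distinct elements of $H^\omega$ take distinct values at almost every $g$, which gives the inequality. Thus for $\eps>0$ the set $S=\{\theta\mid|a^\omega(\theta)|\geq\eps\}$ is finite. For almost every $g$ we have $|a_g(h)|\leq\eps$ for all $h\notin\{\theta(g)\mid\theta\in S\}$. Otherwise, choosing an offending $h$ for almost every $g$ would define an element of $S$ different from all elements of $S$. Hence both sides of the equation are within $\eps\sup_g\|b_g\|$ of $\sum_{\theta\in S}b^\omega(\theta)a^\omega(\theta)$.
\end{proof}

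In this section and the next one, $\pi\colon G\to M_n(\ell^1(H))$ is a non-zero representation. Set
\[
M=\sup_g\|\pi(g)\|,\qquad f=\pi(1),\qquad E=f\,\ell^1(H)^n .
\]
Then $E$ is a weak* closed right $\ell^1(H)$-module of columns, generated by the columns of $f$. The group $G\times H$ acts on $E$ by $(g,h)\xi=\pi(g)\xi h^{-1}$. This action is isometric for the norm
\[
\|\xi\|_\pi=\sup_{g\in G}\|\pi(g)\xi\|,
\]
which is weak* lower semicontinuous and satisfies $\|\xi\|\leq\|\xi\|_\pi\leq M\|\xi\|$.

\begin{lemma}\label{l;norm}
Let $\xi\in E$.
\begin{itemize}
\item[\textup{(i)}] If $\xi$ is the weak* limit of a bounded family $(\xi_g)$ in $E$, then
\[
\lim_g\|\xi_g\|_\pi\geq\|\xi\|_\pi+M^{-1}\lim_g\|\xi_g-\xi\|.
\]
\item[\textup{(ii)}] If $C\subseteq E$ is compact and $r<\|\xi\|_\pi$, then only finitely many $h\in H$ satisfy $\|\eta h-\xi\|_\pi\leq r$ for some $\eta\in C$.
\end{itemize}
\end{lemma}

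\begin{proof}
For $t\in G$ the vectors $\pi(t)(\xi_g-\xi)$ tend to zero pointwise. Therefore
\[
\lim_g\|\pi(t)\xi_g\|=\|\pi(t)\xi\|+\lim_g\|\pi(t)(\xi_g-\xi)\|\geq\|\pi(t)\xi\|+M^{-1}\lim_g\|\xi_g-\xi\|,
\]
and (i) follows by taking the supremum over $t$. If $\eta_k\in C$ and the $h_k\in H$ are distinct, then $\eta_kh_k\to0$ in the weak* topology. So (ii) follows from lower semicontinuity.
\end{proof}

For $\theta\in H^\omega$ we define two linear maps on $E$, both contractive for $\|\cdot\|_\pi$, by
\[
Y_\theta\xi=\wlim_g\,\pi(g)\xi\,\theta(g)^{-1},\qquad Y'_\theta\xi=\wlim_g\,\pi(g^{-1})\xi\,\theta(g).
\]
The vectors $Y_\theta\xi$, $\theta\in H^\omega$, are called the \emph{profiles} of $\xi$. Note that $\xi$ and $\xi h$ have the same set of profiles. Let $V_\theta$ be the closed subspace of those $\xi$ for which the limit defining $Y_\theta\xi$ exists in norm. By Lemma~\ref{l;norm}(i),
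\begin{equation}\label{eq;KK}
\xi\in V_\theta\iff\|Y_\theta\xi\|_\pi=\|\xi\|_\pi .
\end{equation}
Write $\theta\sim\theta'$ if $\theta'=h\theta$ for some $h\in H$. In that case $Y_{\theta'}\xi=(Y_\theta\xi)h^{-1}$ and $V_{\theta'}=V_\theta$. If $\theta\not\sim\theta'$, then $\theta(g)\theta'(g)^{-1}$ leaves every finite set along $\omega$, and so
\begin{equation}\label{eq;orth}
Y_{\theta'}V_\theta=\{0\},\qquad\theta'\not\sim\theta.
\end{equation}
Let $\Theta$ be a set of representatives for $\sim$, so that each element of $H^\omega$ is uniquely of the form $y\theta$ with $y\in H$ and $\theta\in\Theta$. Since $(Y_\theta\xi)(y)=\lim_g(\pi(g)\xi)(y\theta(g))$, Lemma~\ref{l;discrete} gives
\begin{equation}\label{eq;sum}
\sum_{\theta\in\Theta}\|Y_\theta\xi\|\leq M\|\xi\|.
\end{equation}

The spaces $V_\theta$ can be recognized without reference to $\omega$.

\begin{definition}
Let $\Omega(\xi)$ be the norm closure of the $G\times H$-orbit of $\xi\in E$. We say that $\xi$ is \emph{tight} if $\Omega(\xi)\subseteq CH$ for some compact set $C\subseteq E$.
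\end{definition}

\begin{lemma}\label{l;tight}
A vector is tight if and only if it belongs to some $V_\theta$.
\end{lemma}

\begin{proof}
If $\Omega(\xi)\subseteq CH$, choose $\theta(g)$ with $\pi(g)\xi\theta(g)^{-1}\in C$. Then $\xi\in V_\theta$.

Conversely let $\xi\in V_\theta$ with $\|\xi\|_\pi=1$, and set $\eta=Y_\theta\xi$. We measure distances with $\|\cdot\|_\pi$. As the action is isometric, $\Omega:=\Omega(\xi)=\Omega(\eta)$ and this set consists of unit vectors. For $0<\eps\leq1/4$ the set
\[
A=\{g\in G\mid\|(g,\theta(g))\xi-\eta\|_\pi\leq\eps/3\}
\]
belongs to $\omega$, so $G=FAA^{-1}$ with $F$ finite. If $a,b\in A$, then $(a,\theta(a))(b,\theta(b))^{-1}$ moves $\eta$ by at most $2\eps/3$. Hence every point of $\Omega$ is within $\eps$ of a point of $\pi(F)\eta H$. By Lemma~\ref{l;norm}(ii), only finitely many points of $\pi(F)\eta H$ are within $3/4$ of a given point of $\Omega$. Since $\eps$ is arbitrary, the closed balls of radius $1/2$ in $\Omega$ are totally bounded, hence compact. Now take $\eps=1/4$ and let $C$ be the union of those balls whose centers are in $\pi(F)\eta$.
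\end{proof}

A vector may break into several profiles. The idempotence of $\omega$ prevents them from breaking any further.

\begin{lemma}\label{l;profile}
Every profile is tight.
\end{lemma}

\begin{proof}
Fix $\xi\in E$ and let $\Q$ be the set of its non-zero profiles. It is $H$-invariant, and by \eqref{eq;sum} it contains only finitely many $H$-orbits on which $\|\cdot\|_\pi$ exceeds a given positive number.

We first show that each $\eta\in\Q$ is a profile of some $\eta'\in\Q$, which we call a parent of $\eta$. Write $\eta=Y_\theta\xi$. By Lemma~\ref{l;omega}(i),
\[
\eta=\wlim_g\,\pi(g)\eta_g,\quad\text{where}\quad\eta_g=\wlim_{g'}\,\pi(g')\xi\,\theta(gg')^{-1}\in\Q\cup\{0\}.
\]
By lower semicontinuity $\|\eta_g\|_\pi\geq\|\eta\|_\pi/2$ for almost every $g$. Hence almost all $\eta_g$ lie in a single orbit, say $\eta_g=\eta'\theta'(g)^{-1}$ with $\eta'\in\Q$, and then $\eta=Y_{\theta'}\eta'$.

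By Lemma~\ref{l;tight} and \eqref{eq;orth}, the non-zero profiles of a non-zero tight vector form a single $H$-orbit and have the same $\|\cdot\|_\pi$-norm as that vector. Suppose that $\Q$ contains vectors which are not tight, and let $r$ be the largest of their $\|\cdot\|_\pi$-norms. Let $\eta\in\Q$ be any vector with $\|\eta\|_\pi=r$ and let $\eta'$ be a parent, so that $\|\eta'\|_\pi\geq r$. If the inequality were strict, then $\eta'$ would be tight and could not have a profile of norm $r$. Thus $\|\eta'\|_\pi=r$, and $\eta'$ is tight by \eqref{eq;KK}. Choosing parents therefore defines an injection from the finite set of all orbits of norm $r$ in $\Q$ into the subset of the tight ones. So they are all tight, contrary to the choice of $r$.
\end{proof}

We can now construct the diagonal.

\begin{theorem}\label{thm;diag}
Let $\I$ be the set of the non-zero spaces $V_\theta$. There are idempotents $P_V$ on $E$, $V\in\I$, so that:
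\begin{itemize}
\item[\textup{(i)}] $P_V$ has range $V$ and is contractive for $\|\cdot\|_\pi$, and $P_VP_W=0$ for $V\neq W$;
\item[\textup{(ii)}] $\sum_V\|P_V\xi\|\leq M^2\|\xi\|$ and $\sum_VP_V\xi=\xi$, for all $\xi\in E$;
\item[\textup{(iii)}] the group $G\times H$ permutes $\I$, and $sP_Vs^{-1}=P_{sV}$ for all $s\in G\times H$.
\end{itemize}
\end{theorem}

\begin{proof}
For $\theta\in\Theta$ set $P_\theta=Y'_\theta Y_\theta$. Let $\eta$ be tight and write $\pi(g^{-1})\eta\,\theta(g)=c_gk_g$, with $c_g$ in a compact set and $k_g\in H$. If $k_g$ leaves every finite set along $\omega$, then $Y'_\theta\eta=0$. Otherwise $k_g$ is constant almost everywhere and the limit $\zeta=Y'_\theta\eta$ exists in norm. Then $(g,\theta(g))\zeta\to\eta$ in norm. In both cases $Y'_\theta\eta\in V_\theta$, and so Lemma~\ref{l;profile} gives $P_\theta E\subseteq V_\theta$. Since the action is isometric, $P_\theta$ is the identity on $V_\theta$. Together with \eqref{eq;orth} this proves (i).

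The inequality in (ii) follows from \eqref{eq;sum}. For $x\in H$ and every $g\in G$ we have
\[
\xi(x)=\sum_{h\in H}\pi(g^{-1})(xh^{-1})\,(\pi(g)\xi)(h).
\]
Lemma~\ref{l;discrete} turns this into
\[
\xi(x)=\sum_{\theta\in\Theta}\sum_{y\in H}\Big(\lim_g\pi(g^{-1})\big(x\theta(g)^{-1}y^{-1}\big)\Big)(Y_\theta\xi)(y).
\]
As $Y_\theta\xi$ is summable, the limit may be taken out of the inner sum, which therefore equals $(Y'_\theta Y_\theta\xi)(x)$. This proves (ii).

By Lemma~\ref{l;tight}, the union of the members of $\I$ is the set of tight vectors, which is invariant under $G\times H$. By (i), the sum of two non-zero vectors from different members of $\I$ lies in no member of $\I$. Hence the members of $\I$ are the maximal linear subspaces consisting of tight vectors, and so they are permuted. Finally $sP_Vs^{-1}$ and $P_{sV}$ agree on every member of $\I$, hence on $E$.
\end{proof}

We call the members of $\I$ the \emph{blocks} of $\pi$. For a block $V$, let $K_V$ be its stabilizer in $G\times H$, let $D_V=K_V\cap H$, and let $E_V$ be the closed span of $VH$. If $T$ is a bounded operator on $V$ commuting with $D_V$, then
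\begin{equation}\label{eq;extend}
\widetilde T\xi=\sum_{D_Vh\in D_V\backslash H}\big(TP_V(\xi h^{-1})\big)h,\qquad\xi\in E,
\end{equation}
is the unique bounded $\ell^1(H)$-module map which agrees with $T$ on $V$ and vanishes on the blocks outside the $H$-orbit of $V$. By Theorem~\ref{thm;diag} we have $\|\widetilde T\|\leq M^2\|T\|$. Like every module map on $E$, it is left multiplication by a unique matrix in $fM_n(\ell^1(H))f$, with which we identify it.

\begin{corollary}\label{cor;fg}
There are only finitely many $H$-orbits of blocks. For each block $V$ there are $\xi_1,\dots,\xi_r\in V$ with
\[
E_V=\sum_j\xi_j\,\ell^1(H)\quad\text{and}\quad V=\sum_j\xi_j\,\ell^1(D_V).
\]
Moreover $E_V$ has no proper dense $\ell^1(H)$-submodule.
\end{corollary}

\begin{proof}
The surjective operators between two Banach spaces form an open set. Hence a small perturbation of a finite generating family of a Banach module still generates it, and a finitely generated Banach module has no proper dense submodule. In particular $E$ is generated algebraically by its blocks, and so by finitely many vectors each lying in a block. After translating, we may assume that the generators which lie in $VH$ are vectors $\xi_1,\dots,\xi_r$ of $V$. The operator \eqref{eq;extend} for $T=1$ is a module projection onto $E_V$ which annihilates the other generators. This gives the first equation, and it shows that every orbit of blocks contains a generator. The second equation follows by applying $P_V$ to the first.
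\end{proof}

\section{Homomorphisms and their graphs}

We begin by describing the model homomorphisms.

\begin{definition}\label{defn;affine}
A subgroup $\Gamma\subseteq G\times H$ is a \emph{virtual graph} if $\Gamma\cap H$ is finite and the projection $G_0$ of $\Gamma$ to $G$ has finite index. Given a unitary representation $\rho\colon\Gamma\to U(d)$, define $m_0\colon G\to M_d(\bbC H)$ by \eqref{eq;affine} on $G_0$ and by zero elsewhere. If $t_1,\dots,t_k$ represent the cosets in $G/G_0$, then the map
\[
m(g)=\big[m_0(t_i^{-1}gt_j)\big]_{i,j=1}^k\in M_{kd}(\bbC H),\qquad g\in G,
\]
is said to be \emph{affine}. A finite direct sum of affine maps is said to be \emph{piecewise affine}.
\end{definition}

The map $m_0$ is multiplicative on $G_0$ and its values have norm at most one, so piecewise affine maps are representations. If $H$ is torsion-free, then a virtual graph is the graph of a homomorphism $\alpha\colon G_0\to H$, and $m_0(g)=\rho(g,\alpha(g))\otimes\alpha(g)$.

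We will find a virtual graph inside each stabilizer $K_V$. What has to be excluded is a flow of ``fractional translations'', like the one that interpolates the shift on $\ell^2(\bbZ)$. The next lemma does this.

\begin{lemma}\label{l;flow}
Let $t\mapsto a_t$ be a bounded norm continuous map from $\bbR$ to $M_n(\ell^1(H))$ with $a_{s+t}=a_sa_t$. Assume that:
\begin{itemize}
\item[\textup{(i)}] for every $\eps>0$ there is an $R$ such that each $a_t$ is within $\eps$ of a matrix supported on at most $R$ points of $H$;
\item[\textup{(ii)}] $\int_\bbR|a_t(1)|\,dt<\infty$.
\end{itemize}
Then $a_0=0$.
\end{lemma}

\begin{proof}
Suppose that $a_0\neq0$. Let $\M$ be the algebra of $n\times n$ matrices over the group von Neumann algebra of $H$, with its faithful normal trace $\tau(a)=\Tr a(1)$. The elements $a_t\pm(1-a_0)$ form a bounded abelian group. Let $T\in\M$ be the square root of an invariant mean of $b^*b$ over this group. Then $T$ is invertible and conjugates the group into the unitaries. Hence $q=Ta_0T^{-1}$ is a non-zero projection and $Ta_tT^{-1}=e^{itx}$ in $q\M q$, for a selfadjoint $x\in q\M q$.

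Let $\nu$ be the spectral distribution of $x$ with respect to $\tau$. Its support is the spectrum of $x$, and $\tau(a_t)=\int e^{it\lambda}\,d\nu(\lambda)$. By (ii), $\nu$ has a continuous density $w$. After multiplying $a_t$ by a character of $\bbR$, we may assume that the largest point of the spectrum of $x$ is $0$. Then $w(0)=0$. For a positive integer $N$ put
\[
c_N=\frac1N\int_0^Na_t\,dt,\qquad\varphi(\lambda)=\int_0^1e^{it\lambda}\,dt,
\]
so that $Tc_NT^{-1}=\varphi(Nx)$. As $\varphi(0)=1$, the spectrum of $c_N$ in $\M$ contains $1$, and so $\|c_N\|\geq1$. As $\varphi\in L^2(\bbR)$, dominated convergence gives
\[
N\,\tau\big(|\varphi(Nx)|^2\big)=\int_\bbR|\varphi(\lambda)|^2\,w(\lambda/N)\,d\lambda\longrightarrow0 .
\]
Therefore $N\tau(c_N^*c_N)\to0$.

The map $t\mapsto a_t$ is uniformly continuous, so there is an integer $k$ with $\|a_s-a_t\|\leq1/4$ whenever $|s-t|\leq1/k$. Take $R$ from (i) for $\eps=1/4$. Then there is a set of at most $kNR$ points of $H$ outside of which every $a_t$, $0\leq t\leq N$, has norm at most $1/2$. The same holds for $c_N$, and the Cauchy--Schwarz inequality yields
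\[
1\leq\|c_N\|\leq\frac12+\big(kNR\,\tau(c_N^*c_N)\big)^{1/2}\longrightarrow\frac12,
\]
a contradiction.
\end{proof}

For a block $V$, the surjective linear isometries of $(V,\|\cdot\|_\pi)$ form a topological group in the strong operator topology. Let $L_V$ be the closure of the image of $K_V$ in this group, and let $\overline D_V$ be the image of $D_V$.

\begin{lemma}\label{l;lc}
The group $L_V$ is locally compact, $\overline D_V$ is a discrete cocompact normal subgroup, and the map $D_V\to\overline D_V$ has finite kernel.
\end{lemma}

\begin{proof}
Fix $\xi\in V$ with $\|\xi\|_\pi=1$ and consider the symmetric set
\[
B=\{s\in K_V\mid\|s\xi-\xi\|_\pi\leq1/2\}.
\]
Let $\eta\in V$. As $\xi$ and $\eta$ lie in the same $V_\theta$, Lemma~\ref{l;tight} applied to $\pi\oplus\pi$ shows that the pair $(\xi,\eta)$ is tight. So $(s\xi,s\eta)=(c,c')h$, with $h\in H$ and $(c,c')$ in a fixed compact set. For $s\in B$, Lemma~\ref{l;norm}(ii) confines $h$ to a finite set. Thus $B\eta$ is relatively compact for every $\eta\in V$. Along any ultrafilter on $B$, both $s$ and $s^{-1}$ therefore converge strongly on $V$, to mutually inverse isometries. Hence the image of $B$ has compact closure $\overline B$ in $L_V$.

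The set $\overline B$ contains the neighborhood $\{l\in L_V\mid\|l\xi-\xi\|_\pi<1/2\}$ of the identity, so $L_V$ is locally compact. By Lemma~\ref{l;norm}(ii), only finitely many elements of $D_V$ are mapped into this neighborhood. So the kernel is finite and $\overline D_V$ is discrete. Being closed and normalized by a dense subgroup, $\overline D_V$ is normal.

Since $\xi$ is tight, there are $s_1,\dots,s_k\in K_V$ such that each $s\in K_V$ satisfies $\|(s\xi)h-s_j\xi\|_\pi\leq1/2$ for some $j$ and some $h\in H$. Here $h\in D_V$, since otherwise $P_V$ would map this difference to a unit vector. Hence $K_V=\bigcup_jD_Vs_jB$. The set $\bigcup_j\overline D_Vs_j\overline B$ is closed, so it equals $L_V$ and $\overline D_V$ is cocompact.
\end{proof}

\begin{proposition}\label{prop;graph}
For every block $V$ the group $L_V$ has a compact open subgroup $U_V$. The preimage $\Gamma_V$ of $U_V$ in $K_V$ is a virtual graph.
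\end{proposition}

\begin{proof}
We drop the subscript from $L_V$ and $D_V$. Suppose that the identity component of $L$ is not compact. A non-compact connected locally compact group contains a closed subgroup topologically isomorphic to $\bbR$ \cite[Section 4.13]{MZ}. So there is a proper continuous homomorphism $\gamma\colon\bbR\to L$. Since $\bbR$ is connected and $\overline D$ is discrete and normal, each $\gamma(t)$ commutes with $D$. Let $a_t\in fM_n(\ell^1(H))f$ be its extension \eqref{eq;extend}. The family $(a_t)$ is bounded and multiplicative, and $a_0\neq0$ is a projection of $E$ onto $E_V$. It is strongly continuous on $E$ by Theorem~\ref{thm;diag}(ii). Applying this to the columns of $f$, we see that it is norm continuous.

\vspace{.1in}
\noindent\textbf{Claim 1.} \textit{For $\xi\in E_V$ and $\eps>0$ there is an $R$ such that each $a_t\xi$ is within $\eps$ of a vector supported on at most $R$ points.}
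\vspace{.1in}

\textit{Proof of Claim 1.} The vectors with this property for all $\eps$ form a closed $H$-invariant subspace. It contains $V$, because for $\xi\in V$ we have $a_t\xi\in\Omega(\xi)\subseteq CH$ with $C$ compact.

\vspace{.1in}
\noindent\textbf{Claim 2.} \textit{For $\xi\in E_V$ we have $\sup_{x\in H}\int_\bbR|(a_t\xi)(x)|\,dt<\infty$.}
\vspace{.1in}

\textit{Proof of Claim 2.} The vectors with this property form an $\ell^1(H)$-submodule of $E_V$. By Corollary~\ref{cor;fg} it suffices to show that it contains a dense subset of $V$. Let $\mu$ be a left Haar measure on $L$ and write $L=\overline DS$ with $S$ compact. For $\eta\in V$ and $x\in H$,
\begin{equation}\label{eq;int}
\int_L|(l\eta)(x)|\,d\mu(l)\leq\int_S\sum_{k\in D}|(l\eta)(xk)|\,d\mu(l)\leq\mu(S)\|\eta\|_\pi .
\end{equation}
The vectors $\xi=\int_L\psi(l)\,l\eta\,d\mu(l)$, with $\psi\in C_c(L)$ and $\eta\in V$, are dense in $V$. As $\gamma$ is proper, the sets $\{t\mid\gamma(-t)l\in\operatorname{supp}\psi\}$ have diameter bounded independently of $l$. Thus $c=\sup_l\int_\bbR|\psi(\gamma(-t)l)|\,dt$ is finite, and \eqref{eq;int} gives
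\[
\int_\bbR|(a_t\xi)(x)|\,dt\leq\int_\bbR\int_L|\psi(\gamma(-t)l)|\,|(l\eta)(x)|\,d\mu(l)\,dt\leq c\,\mu(S)\|\eta\|_\pi .
\]
This proves the claim.
\vspace{.1in}

Applied to the columns of $a_0$, the two claims verify the hypotheses of Lemma~\ref{l;flow}, which contradicts $a_0\neq0$. Hence the identity component of $L$ is compact. By van Dantzig's theorem, applied to the quotient by that component, $L$ has a compact open subgroup $U_V$.

By Lemma~\ref{l;lc}, the group $\Gamma_V\cap H$ is finite and the open subgroup $U_V\overline D$ has finite index in $L$. Its preimage $\Gamma_VD$ has finite index in $K_V$, and has the same projection to $G$ as $\Gamma_V$. Finally, the projection of $K_V$ is the stabilizer in $G$ of a point of $\I/H$, and this set is finite by Corollary~\ref{cor;fg}.
\end{proof}

The solution of the homomorphism problem now follows.

\begin{theorem}\label{thm;main}
Let $G$ and $H$ be discrete groups. For a map $\pi\colon G\to M_n(\ell^1(H))$ the following are equivalent:
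\begin{itemize}
\item[\textup{(i)}] $\pi$ extends to a bounded homomorphism $\ell^1(G)\to M_n(\ell^1(H))$;
\item[\textup{(ii)}] there are a piecewise affine map $m\colon G\to M_N(\bbC H)$ and matrices $u\in M_{n,N}(\ell^1(H))$ and $v\in M_{N,n}(\ell^1(H))$, such that $uvu=u$, the idempotent $vu$ commutes with $m(G)$, and
\[
\pi(g)=u\,m(g)\,v,\qquad g\in G.
\]
\end{itemize}
\end{theorem}

\begin{proof}
If (ii) holds, then $\pi$ is bounded and $\pi(g)\pi(g')=uvu\,m(gg')v=\pi(gg')$.

Assume (i), with $\pi\neq0$, and let $V$ be a block. By the Peter--Weyl theorem, the finite dimensional $U_V$-invariant subspaces have dense union in $V$. By Corollary~\ref{cor;fg} this union generates $E_V$ as a module, and so does one of these subspaces, say $X_V$. Let $u_0$ be the matrix whose columns form an orthonormal basis of $X_V$ for a $U_V$-invariant inner product. Then there is a unitary representation $\rho$ of $\Gamma_V$ with
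\[
\pi(g)u_0h^{-1}=u_0\,\rho(g,h),\qquad(g,h)\in\Gamma_V .
\]
Use the notation of Definition~\ref{defn;affine} for $(\Gamma_V,\rho)$, with $t_1=1$, and let $m_V$ be the resulting affine map. Multiplying by $h$ and averaging, we obtain $\pi(g)u_0=u_0m_0(g)$ for $g\in G_0$. Hence the matrix $u_V=[\pi(t_1)u_0\ \cdots\ \pi(t_k)u_0]$ satisfies $\pi(g)u_V=u_Vm_V(g)$ for all $g\in G$.

Choose one block from each of the finitely many $H$-orbits. Let $m$ be the direct sum of the corresponding $m_V$, and let $u$ be obtained by placing the $u_V$ side by side. Then $\pi(g)u=um(g)$ for all $g$, and the columns of $u$ generate $E$. So $uv_0=f$ for some matrix $v_0$ over $\ell^1(H)$, and we may replace $v_0$ by $m(1)v_0f$.

Consider the Hilbert space of the $N\times n$ matrices $v$ over $\ell^2(H)$ with $v=m(1)vf$. The formula $v\mapsto m(g)v\pi(g^{-1})$ defines a uniformly bounded action of $G$ on it, which is isometric for an equivalent norm. By the Ryll-Nardzewski theorem \cite{NA}, a group of linear isometries has a fixed point in every non-empty invariant weakly compact convex set. Let $v$ be a fixed point in the closed convex hull of the orbit of $v_0$. That orbit is bounded in the $\ell^1$-norm and consists of solutions of $uv=f$. Hence $v$ has entries in $\ell^1(H)$, and
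\[
uv=f,\qquad m(g)v=v\pi(g),\quad g\in G.
\]
It follows that $uvu=u$, that $m(g)vu=v\pi(g)u=vum(g)$, and that $um(g)v=\pi(g)uv=\pi(g)$.
\end{proof}

\begin{remark}
The passage to a direct summ, that is the idempotent $vu$, cannot be avoided. When $G$ is trivial a homomorphism is just an idempotent over $\ell^1(H)$, and Theorem~\ref{thm;main} makes no attempt to classify those. It says that such an idempotent is the only ingredient of a homomorphism which does not come from group theory.
\end{remark}

Taking $G=\bbZ$, we obtain the non-abelian form of the theorem of Beurling and Helson.

\begin{corollary}\label{cor;BH}
For an invertible element $a\in\ell^1(H)$ the following are equivalent:
\begin{itemize}
\item[\textup{(i)}] $\sup_{j\in\bbZ}\|a^j\|<\infty$;
\item[\textup{(ii)}] there are $k\geq1$, $\lambda_i\in\bbT$, $h_i\in H$, and a row $u$ and a column $v$ over $\ell^1(H)$, such that $uv=1$ and $a^ku=u\dg(\lambda_1h_1,\dots,\lambda_Nh_N)$.
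\end{itemize}
\end{corollary}

\begin{proof}
If (ii) holds and $d$ is the diagonal matrix, then $a^{kj}=ud^jv$ for all $j\in\bbZ$, which gives (i). Conversely let $\pi(j)=a^j$. Choose $k\geq1$ so that each of the finitely many groups $\Gamma_V$ in the previous proof contains an element $(k,h_V)$. For the entries of $u$ take bases of the spaces $X_V$ consisting of eigenvectors of $(k,h_V)$. They generate $\ell^1(H)$ as a right module, and this provides $v$.
\end{proof}

\section{Isomorphisms and stable isomorphisms}

We first recall some facts. The FC-center $\Delta(H)$ is the subgroup of the elements with finite conjugacy class, and $H$ is ICC if $\Delta(H)=\{1\}$. If the conjugates of $b\in\ell^1(H)$ by a finite index subgroup form a relatively compact set, then $b$ is supported on $\Delta(H)$. If $H$ has no non-trivial finite normal subgroup, then $\Delta(H)$ is torsion-free and abelian \cite[Section 4.1]{Pas}. A torsion-free abelian group $Z$ has connected dual, so $\ell^1(Z)$ has no idempotents other than $0$ and $1$. For such $Z$, every invertible $a\in\ell^1(Z)$ with $\sup_{j\in\bbZ}\|a^j\|<\infty$ belongs to $\bbT Z$, by \cite{BH}; see also \cite[Section 4.7]{Rud}.

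The complex algebras $\ell^1(G)$ and $\ell^1(H)$ are \emph{Morita equivalent} if there is an algebra isomorphism
\begin{equation}\label{eq;Morita}
\phi\colon\ell^1(G)\longrightarrow fM_n(\ell^1(H))f,
\end{equation}
where $f$ is a full idempotent, that is, $1=\sum_ix_ify_i$ for finitely many $x_i,y_i\in M_n(\ell^1(H))$. This holds whenever $M_k(\ell^1(G))\simeq M_n(\ell^1(H))$, as one sees by compressing with a rank-one projection of $M_k(\bbC)$. Morita equivalent algebras have isomorphic centers, and every linear map on $f\ell^1(H)^n$ which commutes with $fM_n(\ell^1(H))f$ is right multiplication by a unique element of $\ell^1(H)$ \cite[Section 18]{Lam}. A homomorphism from a Banach algebra onto a semisimple Banach algebra is continuous \cite{Joh}, and group algebras are semisimple. Hence $\phi$ and $\phi^{-1}$ are bounded, and $\pi=\phi|_G$ is a representation.

\begin{lemma}\label{l;onto}
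Let $\pi$ be a representation and $f=\pi(1)$. Assume that there is a finite set $\X\subseteq M_n(\ell^1(H))$ such that the weak* closed absolutely convex hull of $\X\pi(G)$ contains $hf$ for all $h\in H$. Then for every block $V$ the projection of $\Gamma_V$ to $H$ has finite index, and $D_V=\Delta(H)$. The assumption holds when $\pi$ comes from \eqref{eq;Morita}.
\end{lemma}

\begin{proof}
Let $G_0$ and $H_0$ be the projections of $\Gamma_V$, and choose $\xi\in V$ and $x\in H$ with $\xi(x)\neq0$. We have $\pi(G_0)\xi\subseteq(U_V\xi)H_0$ and $G_0$ has finite index. Hence $\X\pi(G)\xi\subseteq CH_0$ for a compact set $C\subseteq\ell^1(H)^n$. Choose a finite set $F\subseteq H$ outside of which all members of $C$ are bounded by $|\xi(x)|/2$. Outside of $FH_0$ the same bound holds for all members of the weak* closed absolutely convex hull of $CH_0$. That hull contains $h\xi$ for every $h\in H$, and $(h\xi)(hx)=\xi(x)$. Therefore $H=FH_0$.

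The compact group $U_V$ acts on the discrete group $\overline D_V$ by conjugation, with finite orbits. Since $D_V\to\overline D_V$ has finite kernel, each element of $D_V$ has finitely many $H_0$-conjugates. Thus $D_V\subseteq\Delta(H)$. Conversely let $k\in\Delta(H)$ and write $V=V_\theta$. Then $\theta(g)k\theta(g)^{-1}$ is constant almost everywhere, so $V_\theta k\subseteq V_\theta$ and $k\in D_V$.

In the situation of \eqref{eq;Morita} we have $hf=\sum_ix_i(fy_ihf)$, and the norms of $\phi^{-1}(fy_ihf)$ are bounded independently of $h$. So we may take for $\X$ a large multiple of the set of the $x_i$.
\end{proof}

\begin{theorem}\label{thm;virtual}
Let $G$ and $H$ be discrete groups. If $\ell^1(G)$ and $\ell^1(H)$ are Morita equivalent, then there are finite index subgroups $G_0\subseteq G$ and $H_0\subseteq H$, with finite normal subgroups $N\subseteq G_0$ and $F\subseteq H_0$, such that $G_0/N\simeq H_0/F$.
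\end{theorem}

\begin{proof}
Let $V$ be a block of $\pi=\phi|_G$. Let $G_0$ and $H_0$ be the projections of $\Gamma_V$, and set $N=\Gamma_V\cap G$ and $F=\Gamma_V\cap H$. Both $G_0/N$ and $H_0/F$ are isomorphic to $\Gamma_V/(N\times F)$. In view of Proposition~\ref{prop;graph} and Lemma~\ref{l;onto}, it remains to show that $N$ is finite.

Let $0\neq\xi\in V$. As $f$ is full, there is a row $y$ over $\ell^1(H)$ with $\xi yf\neq0$. Put $b=\phi^{-1}(\xi yf)$. The set $\pi(N)\xi\subseteq U_V\xi$ is relatively compact, and hence so is $Nb\subseteq\ell^1(G)$. Since $b\neq0$, this forces $N$ to be finite.
\end{proof}

In general one cannot conclude that $G\simeq H$. For example $\bbZ\times\bbZ/4$ and $\bbZ\times(\bbZ/2)^2$ have isomorphic $\ell^1$-algebras. A condition on the FC-center of just one of the groups is enough to remove the ambiguity.

\begin{theorem}\label{thm;rigid}
Let $H$ be a discrete group whose FC-center is central and torsion-free. For any discrete group $G$ the following are equivalent:
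\begin{itemize}
\item[\textup{(i)}] $G$ and $H$ are isomorphic;
\item[\textup{(ii)}] $\ell^1(G)$ and $\ell^1(H)$ are isomorphic as complex algebras;
\item[\textup{(iii)}] $M_k(\ell^1(G))$ and $M_n(\ell^1(H))$ are isomorphic as complex algebras, for some $k,n\geq1$;
\item[\textup{(iv)}] $\ell^1(G)$ and $\ell^1(H)$ are Morita equivalent.
\end{itemize}
\end{theorem}

\begin{proof}
Only the implication from (iv) to (i) needs proof. Let $Z=\Delta(H)$. The center of $\ell^1(H)$ is $\ell^1(Z)$, so $\ell^1(G)$ has no non-trivial central idempotents. Hence $G$ has no non-trivial finite normal subgroup, and $\Delta(G)$ is torsion-free and abelian.

Let $V$ be a block of $\pi=\phi|_G$. By Lemma~\ref{l;onto} we have $D_V=Z$. Let $\C$ be the algebra of bounded operators on $V$ which commute with $Z$. Since $Z$ is central, $L_V\subseteq\C$.

\vspace{.1in}
\noindent\textbf{Claim 1.} \textit{The algebra $\C$ is commutative and $H$ acts transitively on the blocks.}
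\vspace{.1in}

\textit{Proof of Claim 1.} The formula $j(T)=\phi^{-1}(\widetilde T)$ defines a bounded injective homomorphism $j\colon\C\to\ell^1(G)$. By the uniqueness in \eqref{eq;extend},
\[
j(sTs^{-1})=g\,j(T)\,g^{-1},\qquad s=(g,h)\in K_V .
\]
As $V$ is finitely generated over $\ell^1(Z)$, the open mapping theorem shows that the strong and the norm topologies agree on $\C$. Hence $\{lTl^{-1}\mid l\in U_V\}$ is compact. So the conjugates of $j(T)$ by a finite index subgroup of $G$ form a relatively compact set, and $j(\C)\subseteq\ell^1(\Delta(G))$. It follows that $\C$ is commutative and that the idempotent $j(1)$ equals $1$. The latter means that $E_V=E$.

\vspace{.1in}
\noindent\textbf{Claim 2.} \textit{The right action on $V$ is an isomorphism of $\ell^1(Z)$ onto $\C$.}
\vspace{.1in}

\textit{Proof of Claim 2.} Corollary~\ref{cor;fg} gives a bounded module surjection $\ell^1(Z)^r\to V$. The $\ell^1(Z)$-module $\ell^1(H)^n$ is isomorphic to an $\ell^1$-direct sum of copies of $\ell^1(Z)$. By the open mapping theorem, the module map $\xi\mapsto P_V(f\xi)$ therefore lifts to a bounded module map $\ell^1(H)^n\to\ell^1(Z)^r$. Its restriction to $V$ splits the surjection. Thus $V\simeq e\,\ell^1(Z)^r$ for a non-zero idempotent matrix $e$, and $\C\simeq eM_r(\ell^1(Z))e$.

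Evaluation at a character $\zeta$ of $Z$ maps this corner onto $\hat e(\zeta)M_r(\bbC)\hat e(\zeta)$. By Claim 1 the latter is commutative, so $\hat e(\zeta)$ has rank at most one. The dual of $Z$ is connected, so the rank is one everywhere. Comparing Fourier transforms, we find that $\Tr e=1$ and $x=\Tr(x)e$ for every $x$ in the corner. This proves the claim.
\vspace{.1in}

By Claim 1, each $g\in G$ is the first coordinate of some $s\in K_V$. The powers of $s$ are bounded on $V$. By Claim 2 and the theorem of Beurling and Helson, $s$ acts on $V$ as an element of $\bbT Z$. Hence there are $\chi(g)\in\bbT$ and $\alpha(g)\in H$ with
\begin{equation}\label{eq;alpha}
\pi(g)\xi=\chi(g)\,\xi\,\alpha(g),\qquad\xi\in V.
\end{equation}
They are unique, since $D_V=Z$ and $\ell^1(Z)$ acts faithfully on $V$. So $\alpha$ is a homomorphism. If $\alpha(g)=1$, then $\pi(g)$ acts as the scalar $\chi(g)$ on $E_V=E$, and $g=1$ because $\phi$ is injective.

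It remains to show that $\alpha$ is onto. By \eqref{eq;alpha}, the projection of $K_V$ to $H$ is $H_1=\alpha(G)Z$, which has finite index by Lemma~\ref{l;onto}. Let $Q$ be the sum of the $P_W$, over the blocks $W=Vh$ with $h\in H_1$. Then $Q$ commutes with $\pi(G)$ and with the action of $H_1$. So it is right multiplication by a non-zero idempotent of $\ell^1(H)$ commuting with $H_1$. This idempotent lies in $\ell^1(Z)$ and therefore equals $1$. Thus every block is of the form $Vh$ with $h\in H_1$, which gives $H=ZH_1=H_1$.

Finally let $z\in Z$ and $b=\phi^{-1}(zf)$. By \eqref{eq;alpha} we have $\xi z=\sum_gb(g)\chi(g)\,\xi\alpha(g)$ for all $\xi\in V$. Applying $P_V$ and using faithfulness, we obtain
\[
z=\sum_{g\,:\,\alpha(g)\in Z}b(g)\chi(g)\,\alpha(g).
\]
So $z\in\alpha(G)$, and $\alpha(G)=H_1=H$.
\end{proof}

\begin{remark}
Besides the ICC groups, Theorem~\ref{thm;rigid} applies to every group in which $x^k=y^k$, $k\geq1$, implies $x=y$. Such a group is torsion-free. If $z\in\Delta(H)$ and $x\in H$, then $(zxz^{-1})^k=x^k$ for some $k\geq1$, and so $z$ is central. This class contains the torsion-free nilpotent groups and the bi-orderable groups.
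\end{remark}

For ICC groups we can identify the isomorphisms themselves.

\begin{proposition}\label{prop;icc}
Let $H$ be an ICC group and let $\pi\colon G\to\ell^1(H)$ be a unital representation. Assume that, for some $R>0$, the weak* closed absolutely convex hull of $R\pi(G)$ contains $H$. Then there are an invertible $u\in\ell^1(H)$, a character $\chi\colon G\to\bbT$ and a surjective homomorphism $\alpha\colon G\to H$ such that
\[
\pi(g)=\chi(g)\,u\,\alpha(g)\,u^{-1},\qquad g\in G.
\]
In particular every algebra isomorphism $\ell^1(G)\to\ell^1(H)$ is of this form, with $\alpha$ bijective.
\end{proposition}

\begin{proof}
By Lemma~\ref{l;onto} all the groups $D_V$ are trivial, so the blocks are finite dimensional by Corollary~\ref{cor;fg}. Choose one block from each $H$-orbit and a basis in each chosen block. By Theorem~\ref{thm;diag}(ii) these vectors form a free basis of the right module $\ell^1(H)$. Since $\ell^1(H)$ has a non-zero multiplicative functional, such a basis consists of a single vector $u$. Left multiplication by $u$ is then bijective, so $u$ is invertible.

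The blocks are the lines $\bbC uh$, $h\in H$, and $G$ permutes them. Hence $u^{-1}\pi(g)u=\chi(g)\alpha(g)$ for homomorphisms $\chi\colon G\to\bbC\setminus\{0\}$ and $\alpha\colon G\to H$, and $|\chi|=1$ by boundedness. The span of $\pi(G)$ is weak* dense in $\ell^1(H)$. So is the span of $\alpha(G)$, and therefore $\alpha$ is onto. If $\pi$ extends to an injective map on $\ell^1(G)$, then $\alpha$ is clearly injective.
\end{proof}

The weak* hypothesis was chosen so that the result applies to the discrete parts of measures on a locally compact group.

\begin{theorem}\label{thm;lc}
Let $G$ and $H$ be second countable locally compact groups which are ICC as abstract groups. Assume that every continuous surjective endomorphism of $H$ has countable kernel. If $L^1(G)$ and $L^1(H)$ are isomorphic as complex algebras, then $G$ and $H$ are isomorphic as topological groups.
\end{theorem}

\begin{proof}
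An isomorphism $\phi\colon L^1(G)\to L^1(H)$ is bicontinuous \cite{Joh}. Since the measure algebra is the multiplier algebra of the group algebra \cite{Wen}, it extends to a bicontinuous isomorphism $\Phi\colon M(G)\to M(H)$. For $\psi\in C_0(H)$ the function $g\mapsto\langle\Phi(\delta_g),\psi\rangle$ is continuous, and
\[
\langle\Phi(\mu),\psi\rangle=\int_G\langle\Phi(\delta_g),\psi\rangle\,d\mu(g),\qquad\mu\in M(G).
\]
Indeed, both assertions hold for the functionals $\nu\mapsto\langle\nu*\phi(a),\psi_0\rangle$ with $a\in L^1(G)$ and $\psi_0\in C_0(H)$, because $\mu*a=\int\delta_g*a\,d\mu(g)$. These functionals form a dense subset of $C_0(H)$. Now approximate the indicator function of $\{1\}$ pointwise by a bounded sequence in $C_c(H)$, and translate. We find that $\kappa(g,h)=\Phi(\delta_g)(\{h\})$ is a Borel function on $G\times H$, and that
\begin{equation}\label{eq;kappa}
\Phi(\mu)(\{h\})=\int_G\kappa(g,h)\,d\mu(g),\qquad\mu\in M(G),\ h\in H.
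\end{equation}

Taking the discrete part is a contractive unital homomorphism $\nu\mapsto\nu_d$ from $M(H)$ onto $\ell^1(H)$. So $\pi(g)=\Phi(\delta_g)_d$ is a unital representation of the abstract group $G$. Apply \eqref{eq;kappa} to the measures $\Phi^{-1}(\delta_h)$. By the bipolar theorem, $\pi$ satisfies the hypothesis of Proposition~\ref{prop;icc} with $R=\|\Phi^{-1}\|$. After conjugating $\phi$ by an invertible discrete measure, we may thus assume that
\[
\Phi(\delta_g)_d=\chi(g)\delta_{\alpha(g)},\qquad g\in G,
\]
where $\alpha\colon G\to H$ is a surjective homomorphism. The graph of $\alpha$ is the Borel set $\{\kappa\neq0\}$. A homomorphism of Polish groups with Borel graph is continuous \cite[Theorems 14.12 and 9.10]{Kec}, so $\alpha$ is continuous.

The same argument applies to $\phi^{-1}$. It gives a continuous surjective homomorphism $\beta\colon H\to G$ and an invertible $w\in\ell^1(G)$ such that, for $\Psi=w^{-1}\Phi^{-1}(\cdot)w$, the number $\Psi(\nu)(\{g\})$ is the $\nu$-integral of a function vanishing off $\beta^{-1}(g)$. As $\ker\beta\subseteq\ker(\alpha\circ\beta)$ is countable, $\nu_d=0$ implies $\Psi(\nu)_d=0$.

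Suppose that $\alpha(g)=1$. Then $\nu=\Phi(\delta_g)-\chi(g)\delta_1$ has no discrete part, so the discrete measure $\Psi(\nu)=w^{-1}(\delta_g-\chi(g)\delta_1)w$ is zero and $g=1$. Hence $\alpha$ is a continuous bijective homomorphism, and it is a homeomorphism by the open mapping theorem for second countable locally compact groups.
\end{proof}

\begin{corollary}
Two connected Lie groups with trivial center are isomorphic if and only if their $L^1$-algebras are isomorphic as complex algebras.
\end{corollary}

\begin{proof}
Conjugacy classes in a connected group are connected, so the finite ones are central. A continuous surjective endomorphism of a connected Lie group has zero dimensional, hence countable, kernel. Now apply Theorem~\ref{thm;lc}.
\end{proof}

Centrality of the FC-center was used in Theorem~\ref{thm;rigid} to make the stabilizer of a block act by module maps. We do not know whether $\ell^1(H)$ determines $H$ for every torsion-free group $H$. For a non-discrete group $H$, Theorem~\ref{thm;main} describes the discrete part of any bounded multiplicative map $G\to M(H)$, but it says nothing about the continuous part. We close by asking for the form that Theorem~\ref{thm;main} should take in that setting.

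\end{document}
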